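\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\osc}{osc}
\newcommand{\R}{\mathbb R}
\newcommand{\LL}{\mathcal L}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[The Dirichlet problem without connectivity]{The Dirichlet problem for
elliptic equations with Carleson coefficients and singular drift: a geometric
characterization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Omega\subset\R^{n+1}$, $n\ge2$, be a bounded open set with interior
corkscrews and Ahlfors regular boundary. No connectivity is assumed. Let $\LL$ be
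an elliptic operator in divergence or nondivergence form whose drift, and the
oscillation of whose matrix, satisfy the quadratic Carleson condition. We prove
that $\LL$ has H\"older decay at the boundary and weak-$A_\infty$ elliptic measure
if and only if $\partial\Omega$ is uniformly rectifiable and $\Omega$ satisfies the
weak local John condition. For divergence form operators without drift the decay
is automatic. Thus the theorem of Azzam, Hofmann, Martell, Mourgoglou and Tolsa
for the Laplacian holds for all Dahlberg--Kenig--Pipher operators. We also prove a
Carleson perturbation theorem, with drifts, in the same class of open sets.
\end{abstract}
\maketitle

\section{Introduction and Background}

Throughout, $\Omega\subset\R^{n+1}$, $n\ge2$, is a bounded open set. We put
$E=\partial\Omega$, $\sigma=\mathcal H^n|_E$, $\delta(X)=\dist(X,E)$ and
$\Delta(X,r)=E\cap B(X,r)$. For $\xi\in E$ and $r<\operatorname{diam}E$ we assume
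that $\sigma(\Delta(\xi,r))\approx r^n$, and that $\Omega\cap B(\xi,r)$ contains a
ball of radius $cr$. The operators are
\[
\LL=\dv A\nabla+\mathbf b\cdot\nabla\qquad\text{or}\qquad
\LL=A\cdot\nabla^2+\mathbf b\cdot\nabla ,
\]
where $A$ is real, bounded, measurable and uniformly elliptic, and
$\delta|\mathbf b|$ is bounded. Solutions are weak in the first case. In the second
case $A$ is symmetric and solutions belong to $W^{2,n+1}_{\rm loc}$. We then assume
interior solvability: $\LL u=f$, with bounded $f$ and continuous boundary values,
can be solved in every $O\Subset\Omega$ with the exterior cone property. This holds,
for example, when $A$ has locally small BMO norm \cite{CFL}. A \emph{subsolution}
is a continuous function which obeys the comparison principle with respect to
solutions.

\begin{definition}\label{regular}
We call $\LL$ \emph{regular} in $\Omega$ if the following three properties hold.

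(CD) The Dirichlet problem with continuous data has a solution in
$C(\overline\Omega)$. It is represented by the elliptic measure $\omega^X$.

(H) If $w\ge0$ is a subsolution in $\Omega\cap B(\xi,r)$, $\xi\in E$, which vanishes
continuously on $\Delta(\xi,r)$, then $w(X)\le C(|X-\xi|/r)^\gamma\sup w$.

(W) The elliptic measure is in weak-$A_\infty$: for $\xi\in E$,
$r<\operatorname{diam}E/4$, Borel $F\subset\Delta(\xi,r)$ and $X\notin B(\xi,4r)$,
\[
\omega^X(F)\le C\big(\sigma(F)/r^n\big)^\kappa\,\omega^X(\Delta(\xi,2r)).
\]
\end{definition}

For $\LL=\dv A\nabla$, properties (CD) and (H) always hold, and (W) is equivalent
to the solvability of the $L^p$ Dirichlet problem for some $p<\infty$ \cite{HLe}.
When $\omega$ is doubling, (W) is the $A_\infty$ condition.

\begin{definition}
A bounded function $\alpha\ge0$ in $\Omega$ is a \emph{Carleson function} if
$\int_{\Omega\cap B(\xi,r)}\alpha^2\delta^{-1}dX\le Cr^n$ for $\xi\in E$ and $r>0$.
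With $B_X=B(X,\delta(X)/2)$, we consider the conditions
\begin{align}
&\osc_{B_X}A+\delta(X)\sup_{B_X}|\mathbf b|
&&\text{is a Carleson function},\label{osc}\\
&\sup_{B_X}|A_0-A_1|+\delta(X)\sup_{B_X}|\mathbf b_0-\mathbf b_1|
&&\text{is a Carleson function}.\label{pert}
\end{align}
\end{definition}

By a covering argument, the factor $1/2$ in $B_X$ may be replaced by any number in
$(0,1)$. A bounded drift satisfies its part of \eqref{osc} trivially.

In Lipschitz domains, the stability of $A_\infty$ under \eqref{pert} was proved for
divergence form operators by Fefferman, Kenig and Pipher \cite{FKP}, and with drifts
by Hofmann and Lewis \cite{HL}. Kenig and Pipher \cite{KP} obtained $A_\infty$ when
$\delta\sup_{B_X}|\nabla A|$ is a Carleson function; this is the DKP condition. Our
starting point is the following result of Rios (see also \cite{DW}).

\begin{theorem}[\cite{R}, Theorems 2.1 and 2.3]\label{rios}
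Let $\Omega$ be a Lipschitz domain and let the drifts be bounded. In the
nondivergence case assume {\rm(CD)} and that the matrices have small BMO norm. Then
\eqref{osc} implies $\omega\in A_\infty$ in both forms, and \eqref{pert} preserves
$A_\infty$ in nondivergence form.
\end{theorem}

For the Laplacian, the optimal class of open sets is now known. The set $E$ is
\emph{uniformly rectifiable} (UR) if it has big pieces of Lipschitz images of $\R^n$
\cite{DS}. A \emph{carrot path} from $X\in\Omega$ to $\xi\in E$ is a path such that,
at each of its points $Y$, the remaining length is at most $C\delta(Y)$. The
\emph{weak local John condition} holds if every $X\in\Omega$ is joined by carrot
paths, with a uniform constant, to a subset of $\Delta(X,C\delta(X))$ of measure at
least $c\,\delta(X)^n$.

\begin{theorem}[\cite{AHMMT}]\label{ahmmt}
The following are equivalent.
\begin{enumerate}
\item Harmonic measure satisfies {\rm(W)}.
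\item $E$ is UR and the weak local John condition holds.
\item Every $X\in\Omega$ lies in a chord-arc domain $\Omega_X\subset\Omega$, with
uniform constants, such that
$\operatorname{diam}\Omega_X\approx\dist(X,\partial\Omega_X)\approx\delta(X)$ and
$\sigma(E\cap\partial\Omega_X)\gtrsim\delta(X)^n$.
\end{enumerate}
\end{theorem}

For variable coefficients, the closest results that we know are the following, all
in divergence form. Condition (2) is sufficient for DKP operators with Carleson
drift \cite{H}. In the converse direction, Hofmann, Martell, Mayboroda, Toro and
Zhao \cite{HMMTZ} proved that $A_\infty$ for a DKP operator implies UR,
\emph{provided that $\Omega$ satisfies the Harnack chain condition}. Without
connectivity, UR is obtained in \cite{AGMT} under the stronger hypothesis that
$\sup_{B_X}|\nabla A|\,dX$ is a Carleson measure. The perturbation theorems of
\cite{CHMT} (matrices) and \cite{H} (drifts) also assume Harnack chains. Without
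them, \cite{CHM} proves the stability of a property weaker than (W).

\section{Statement of the results}

Our main result identifies exactly the open sets in which the first assertion of
Theorem \ref{rios} holds.

\begin{theorem}\label{main}
Let $\LL$ be in divergence or nondivergence form and satisfy \eqref{osc}. Then
$\LL$ is regular in $\Omega$ if and only if $E$ is UR and $\Omega$ satisfies the
weak local John condition.
\end{theorem}

\begin{corollary}\label{cor}
Let $\LL=\dv A\nabla$, where $A$, not necessarily symmetric, satisfies \eqref{osc},
for instance the DKP condition. The $L^p$ Dirichlet problem for $\LL$ is solvable
for some $p<\infty$ if and only if $E$ is UR and $\Omega$ satisfies the weak local
John condition.
\end{corollary}

The second assertion of Theorem \ref{rios} also extends. We say that $A$ \emph{has
interior $W^{2,n+1}$ estimates} if, for $X\in\Omega$, $r\le\delta(X)/4$ and
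$B=B(X,r)$,
\[
\|\nabla^2w\|_{L^{n+1}(B)}\le
C\|A\cdot\nabla^2w\|_{L^{n+1}(2B)}+Cr^{-2}\|w\|_{L^{n+1}(2B)} .
\]
This is the case if $A$ has small BMO norm \cite{CFL}, or if $\delta|\nabla A|$ is
bounded.

\begin{theorem}\label{perturb}
Let $\LL_0,\LL_1$ satisfy \eqref{pert}. Suppose that both are in divergence form, or
that both are in nondivergence form and one of $A_0,A_1$ has interior $W^{2,n+1}$
estimates. Then $\LL_0$ is regular if and only if $\LL_1$ is.
\end{theorem}

All the constants in the conclusions depend only on those in the hypotheses.

\subsection{Sharpness and scope}
The geometric condition in Theorem \ref{main} is necessary for each individual
operator, and no smallness is required of the Carleson or BMO norms. The Carleson
condition is already sharp in the half-plane \cite{FKP,R}. We do not treat $n=1$.
In the presence of a drift, or in nondivergence form, (CD) and (H) are conclusions
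in one direction of Theorem \ref{main} and hypotheses in the other. We do not know
whether (H) can be omitted there.

The main difficulty is the necessity of UR. Under \eqref{osc} the matrix may wander
through the whole ellipticity class as one approaches the boundary, so it cannot be
frozen on a Carleson family of regions. We follow instead the flux of the Green
function through flat pieces of $E$, a quantity which slow changes of $A$ do not
affect. We show that the flux increases by a fixed factor near many boundary points,
unless a stopping time occurs. The Green function stopping time and the criterion
for UR come from \cite{HLMN}. Envelopes of cones are used in \cite{DJ}, sliding
comparisons are familiar from Caffarelli's work on free boundaries, and the
averaging of $A$ is that of \cite{R}. Our proof of the weak local John condition is
probabilistic. It avoids the monotonicity formula used in \cite{AHMMT}.

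\section{Preliminary results}

We use freely the maximum principle, the Harnack and weak Harnack inequalities, and
the classical local estimates \cite{GT}. For divergence form equations in Lipschitz
domains we also use Carleson's estimate and the boundary Harnack principle
\cite{CFMS}.

The letter $Q$ denotes a dyadic cube of $E$, with center $x_Q$ and size $\ell(Q)$.
Dyadic cubes have thin boundaries: the points of $Q$ within $\rho\ell(Q)$ of
$E\setminus Q$ have measure at most $C\rho^c\sigma(Q)$. A family $\mathcal F$
\emph{packs} if $\sum_{Q\in\mathcal F,\,Q\subset Q_0}\sigma(Q)\le C\sigma(Q_0)$ for
all $Q_0$. The letter $I$ denotes a closed Whitney cube of $\Omega$, with center
$X_I$. We fix smooth open sets $\Omega_j$ with
$\{\delta>2^{1-j}\}\cap\Omega\subset\Omega_j\subset\{\delta>2^{-j}\}\cap\Omega$.

We quote three geometric results.

\begin{lemma}[\cite{DS}, Lemma IV.1.12]\label{JN}
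Suppose that every $Q_0\in\mathcal F$ has a subset of measure at least
$c\sigma(Q_0)$ whose points lie in at most $M$ cubes of $\mathcal F$ contained in
$Q_0$. Then $\mathcal F$ packs.
\end{lemma}

\begin{lemma}[\cite{HLMN}]\label{whsa}
Let $\mathcal B_\epsilon$ be the family of cubes $Q$ for which there is no open
half-space $H$ with the following properties, where $B=B(x_Q,\epsilon^{-2}\ell(Q))$:
\[
H\cap B\cap E=\emptyset,\qquad \delta\le\epsilon\ell(Q)\text{ on }\partial H\cap B,
\qquad\dist(Q,\partial H)\le2\ell(Q).
\]
If $\mathcal B_\epsilon$ packs for every small $\epsilon$, then $E$ is UR.
\end{lemma}

\begin{lemma}[\cite{HMM}, Lemma 2.2]\label{corona}
Let $E$ be UR and let $\eta_0,K_0>0$. Outside a family which packs, the cubes split
into trees $S$. Each tree has a top cube, and contains all cubes between the top and
any of its members. The tops pack. For each $S$ there is an $\eta_0$-Lipschitz graph
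$\Gamma_S$ such that, for $Q\in S$, the parts of $E$ and of $\Gamma_S$ in
$B(x_Q,K_0\ell(Q))$ lie within $\eta_0\ell(Q)$ of $\Gamma_S$ and of $E$,
respectively.
\end{lemma}

\begin{lemma}\label{graph}
Suppose that $E\cap B(\xi,r/2)$ lies on or below a $1$-Lipschitz graph $\Gamma$. The
cubes $Q\in\mathcal B_\epsilon$ which meet $B(\xi,r/3)$ and satisfy
$\dist(Q,\Gamma)\le\ell(Q)\le r$ have $\sum\sigma(Q)\le C_\epsilon r^n$.
\end{lemma}

\begin{proof}
We may assume $\ell=\ell(Q)\le c\epsilon^2r$. Put $B=B(x_Q,10\epsilon^{-2}\ell)$. If
$\Gamma\cap B$ is within $\epsilon\ell/10$ of a hyperplane, and
$\delta\le\epsilon\ell/2$ on $\Gamma\cap B$, then a small upward translation of that
hyperplane shows that $Q\notin\mathcal B_\epsilon$. The cubes for which the first
property fails contribute $C_\epsilon r^n$, by the weak geometric lemma for Lipschitz
graphs \cite{DS}. If the second fails, $\Gamma\cap2B$ contains a set of measure
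$c_\epsilon\ell^n$ on which $\delta\approx_\epsilon\ell$. These sets have bounded
overlap.
\end{proof}

The next lemma is a form of the criterion of Bennewitz and Lewis \cite{BL}. Note
first that (H) gives
\begin{equation}\label{far}
\omega^X\big(E\setminus\Delta(X,\Lambda\delta(X))\big)\le C\Lambda^{-\gamma}.
\end{equation}

\begin{lemma}\label{BL}
Assume {\rm(CD)} and {\rm(H)}. Then {\rm(W)} holds if and only if there are
$\Lambda,\epsilon,c>0$ such that, for all $X$ and $F$,
\begin{equation}\label{ample}
\sigma\big(\Delta(X,\Lambda\delta(X))\setminus F\big)\le\epsilon\,\delta(X)^n
\quad\Longrightarrow\quad\omega^X(F)\ge c .
\end{equation}
In that case one can take $c=2/3$, and
\begin{equation}\label{strong}
\omega^X(F)\le C\,m_F(X)^\kappa,\qquad
m_F(X)=\sup_{r\ge\delta(X)}r^{-n}\sigma(F\cap B(X,r)).
\end{equation}
\end{lemma}

\begin{proof}
If (W) holds, choose $\Lambda$ by \eqref{far} and cover
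$\Delta(X,\Lambda\delta(X))$ by balls of radius $\delta(X)/10$. This gives
\eqref{ample} with $c=2/3$.

Assume \eqref{ample}. To prove \eqref{strong} we may take $F$ open. Let
$P(s)=\sup\{\omega^X(F):m_F(X)\le s\}$. Let $K$ be the set of $\xi\in E$ such that
$\sigma(F\cap B(\xi,r))\le T_1sr^n$ for all $r$. If $T_1$ is large and
$m_F(X)\le s$, the maximal theorem and \eqref{ample} give $\omega^X(K)\ge c$. If
$T\gg T_1$ and $m_F(Y)=Ts$, then $K$ misses a large multiple of
$\Delta(Y,\delta(Y))$, so $\omega^Y(K)\le c/2$ by \eqref{far}. For small $s$, the
closure of the open set $\{m_F<Ts\}$ misses $F$. The maximum principle in that set,
applied to compact subsets of $F$, gives
\[
\omega^X(F)\le P(Ts)\big(1+c/2-\omega^X(K)\big).
\]
Hence $P(s)\le(1-c/2)P(Ts)$, and \eqref{strong} follows.

Finally let $F\subset\Delta(\xi,r)$. Cover $F$ by boundedly many balls $B'$ of radius
$c'r$, with $c'$ small. On $\Omega\cap\partial(2B')$ we have
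$\omega^Y(F\cap B')\lesssim(\sigma(F)/r^n)^\kappa$ by \eqref{strong}, and
$\omega^Y(\Delta(\xi,2r))\ge1/2$ by \eqref{far}. The maximum principle gives (W).
\end{proof}

Let $V_I$ be the increasing limit of the solutions of
$\LL V=-\ell(I)^{-2}\mathbf 1_I$ in $\Omega_j$ with zero boundary values.

\begin{lemma}\label{potential}
Let $\LL$ be regular. Let $\beta_I\ge0$ satisfy
$\sum_{I\subset B(\xi,r)}\beta_I\ell(I)^n\le Cr^n$ for $\xi\in E$, $r>0$. Then
$\sum_I\beta_IV_I$ is bounded.
\end{lemma}

\begin{proof}
We work with finite sums in $\Omega_j$, with $j$ large, and extend by zero. The
maximum $s$ of $V_I$ is attained in $I$. Move from a maximum point toward a nearest
point of $E$. By (H) we reach a point with $\delta\approx\ell(I)$ at which
$V_I\le s/2$. The inhomogeneous Harnack inequality for $s-V_I$ then gives $s\le C$.
By \eqref{far} and the maximum principle, $V_I(X)\lesssim\omega^X(\Delta_I)$, where
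$\Delta_I=\Delta(X_I,C\ell(I))$.

Let $M=\sup\sum\beta_IV_I$ and fix $X$. If $\Lambda$ is large, the cubes which miss
$B(X,\Lambda\delta(X))$ contribute at most $M/2$ at $X$, by (H). The others
contribute at most $C\int f\,d\omega^X$, where
$f=\sum\beta_I\mathbf 1_{\Delta_I}$ is summed over those cubes. Duality and Carleson's
embedding theorem give $\int f^qd\sigma\le C_{q,\Lambda}\delta(X)^n$ for all
$1<q<\infty$. By \eqref{strong}, $\omega^X(f>t)\lesssim t^{-q\kappa}$. Taking
$q\kappa>1$ we get $M\le M/2+C$.
\end{proof}

In the last two lemmas of this section, $\LL_0,\LL_1$ are as in Theorem
\ref{perturb} and $\alpha$ is the function in \eqref{pert}. We fix $X$ and rescale
$B(X,\delta(X)/4)$ to the unit ball $B_1$.

\begin{lemma}\label{approx}
Let $1/2\le r<r+\rho\le1$ and $\LL_0w=0$ in $B_{r+\rho}$. There is a solution $h$ of
$\LL_1h=0$ in $B_r$, continuous in $\overline B_r$, with
$|w-h|\le C\rho^{-a}\alpha(X)\sup|w|$. Here $C$ and $a$ are structural constants.
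\end{lemma}

\begin{proof}
If $\alpha(X)$ is not small, take $h=0$. Otherwise let $h=w$ on $\partial B_r$, and
normalize $\sup|w|=1$.

In nondivergence form, both operators have $W^{2,n+1}$ estimates in $B_1$, because
these estimates persist under small perturbations. The Aleksandrov estimate, applied
to $\LL_1(w-h)=(\LL_1-\LL_0)w$, gives the result.

In divergence form, let $G$ be the Green function of $\LL_1$ in $B_r$ with pole $Y$.
Then $|w-h|(Y)\lesssim\alpha(X)\int(|\nabla G|+G)|\nabla w|$. On the annulus at
distance $s$ from $Y$, Caccioppoli's inequality gives
$\int(|\nabla G|+G)^2\lesssim s^{1-n}$. Together with the De Giorgi estimate it also
gives $\int|\nabla w|^2\lesssim\rho^{-2a}s^{n-1+2\gamma}$. Now sum over dyadic $s$.
\end{proof}

\begin{lemma}\label{touch}
Let $\beta\ge\alpha^2$ be bounded, positive, and comparable to $\beta(Y)$ on each ball
$B_Y$. Let $\LL_0U=\epsilon\beta\delta^{-2}$ with $\epsilon>0$. If
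$p\ge C/\epsilon$, no solution $h$ of $\LL_1h=0$ in $B_X$ satisfies $h\ge e^{pU}$ in
$B_X$ with equality at $X$.
\end{lemma}

\begin{proof}
Suppose that $h$ exists. Put $w=p(U-U(X))$, $\beta=\beta(X)$ and
$\mu=p\epsilon\beta$. After rescaling and normalizing, $h\ge e^w$, $h(0)=1$ and
$\LL_0w\approx\mu$ in $B_1$. For $1/2\le r\le1$, let $w_r$ be the $\LL_0$-solution in
$B_r$ with boundary values $w$. Then
\[
w_r(0)\ge c\mu,\qquad 0\le w_r(Y)-w(Y)\le C\mu(r-|Y|)^\gamma .
\]
Harnack's inequality for $h$ gives $w\le C$. Thus $w_1\le C$ and $\mu\le C$.
Harnack's inequality for $C-w_1$ now gives $|w|\le C$ in $B_{3/4}$. Therefore
$h-1\ge w+cw^2$ in $B_{3/4}$.

Put $m(r)=\mu+\sup_{B_r}|w|$. Let $r\ge1/2$, $r+2\rho\le3/4$ and $\rho\le\rho_0$,
with $\rho_0$ small. Lemma \ref{approx} gives an $\LL_1$-solution $\tilde h$ in
$B_{r+\rho}$ with
\[
|\tilde h-w_{r+2\rho}|\le\mathcal R:=C\rho^{-a}\sqrt\beta\,m(r+2\rho).
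\]
The $\LL_1$-solution $z=h-1-\tilde h+\mathcal R+C\mu\rho^\gamma$ is nonnegative on
$\partial B_{r+\rho}$, hence in $B_{r+\rho}$. Moreover
$z(0)\le2\mathcal R-c\mu+C\mu\rho^\gamma\le2\mathcal R-c\mu/2$. So
$\mu\lesssim\mathcal R$, and by Harnack's inequality $z\lesssim\rho^{-a'}\mathcal R$
in $B_r$. It follows that $cw^2\le h-1-w\lesssim\rho^{-a'}\mathcal R$ in $B_r$, and so
\[
m(r)^2\le C\rho^{-a-a'}\sqrt\beta\;m(r+2\rho).
\]
Iterate with $\rho_i=2^{-i}\rho_0$, $r_0=1/2$ and $r_{i+1}=r_i+2\rho_i$. Since $m$ is
bounded, we get $m(r_1)\lesssim\sqrt\beta$. The inequality $\mu\lesssim\mathcal R$
for $i=0$ then gives $\mu\lesssim\beta$. That is, $p\epsilon\le C$.
\end{proof}

\section{Proofs of the Theorems}

\begin{proof}[Proof of Theorem \ref{perturb}]
By symmetry we may assume that $\LL_0$ is regular, and that $\alpha\not\equiv0$. Put
\[
\beta(X)=C\sum_I\Big(\sup_I\alpha^2\Big)
\Big(\frac{\ell(I)\delta(X)}{(\ell(I)+\delta(X)+|X-X_I|)^2}\Big)^{n+1}.
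\]
A ball of radius $r\ge\ell$ contains $O((r/\ell)^n)$ Whitney cubes of size $\ell$.
Summing over dyadic sizes and distances, we find that $\sqrt\beta$ is a Carleson
function, and that $\beta$ is as in Lemma \ref{touch}. By Lemma \ref{potential} there
is $V$ with $\LL_0V=-\beta\delta^{-2}$ and $0\le V\le M$.

Let $0\le g\le1$ be continuous on $E$, and let $u_0$ be the $\LL_0$-solution with
data $g$. Lemma \ref{touch} applies to $U=u_0-V/(8M)$, with a fixed $p$. If
$u_0(X_0)\ge1/2$, then $U(X_0)\ge3/8$. Write $\delta_0=\delta(X_0)$.

\emph{Properties {\rm(CD)} and {\rm(H)}.} Take $g=1$ on $\Delta(X_0,\Lambda\delta_0)$
and $g=0$ off $\Delta(X_0,2\Lambda\delta_0)$, with $\Lambda$ so large that
$u_0(X_0)\ge1/2$. By \eqref{strong}, $u_0\le1/4$ outside a ball
$B=B(X_0,\Lambda_1\delta_0)$. Suppose that $X_0\in\Omega_j$, that $h\ge0$ is an
$\LL_1$-solution in $O=\Omega_j\cap10B$, and that $h\ge1$ on
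$\partial\Omega_j\cap10B$. We claim that $h(X_0)\ge c$.

Let $Y\in O\cap B$ and $B_Y\not\subset\Omega_j$. Then $\delta(Y)\approx2^{-j}$, so a
bounded chain of Whitney balls joins $Y$ to a ball outside $\Omega_j$. The weak
Harnack inequality gives $h(Y)\ge c_1$, where we may take $c_1\le1$. Put
$H=e^ph/c_1+e^{p/4}$. Then $e^{pU}\le H$ at all such points $Y$, on
$\partial\Omega_j\cap10B$, and outside $B$. If $\sup_Oe^{pU}/H$ were larger than $1$,
it would be attained at a point $Y$ with $B_Y\subset O$. This contradicts Lemma
\ref{touch}. Hence $H(X_0)\ge e^{3p/8}$, which proves the claim.

It follows that a subsolution $w\le1$ in $O$, with $w\le0$ on
$\partial\Omega_j\cap10B$, satisfies $w(X_0)\le1-c$. By iteration, the decay in (H)
holds for subsolutions in $\Omega_j\cap B(\xi,r)$ which vanish on
$\partial\Omega_j$, uniformly in $j$. Letting $j\to\infty$ gives (H) for $\LL_1$.
Moreover, the solutions in $\Omega_j$ whose data come from a fixed function in
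$C(\overline\Omega)$ have a common modulus of continuity at $E$. A subsequence
converges, and (CD) follows.

\emph{Property {\rm(W)}.} Let $F$ be compact with $\omega_0^{X_0}(F)\ge1/2$, and let
$\mathbf 1_F\le g\le1$. Let $h$ be the $\LL_1$-solution with data $g$, and put
$H=e^ph+e^{p/4}$. By convexity $e^{pg}\le e^pg+1$, so $\limsup e^{pU}/H\le1$ at $E$.
Lemma \ref{touch} gives $e^{pU}\le H$ in $\Omega$, and hence $h(X_0)\ge c$. Letting
$g\downarrow\mathbf 1_F$ we get $\omega_1^{X_0}(F)\ge c$. Thus \eqref{ample} passes
from $\LL_0$ to $\LL_1$, and Lemma \ref{BL} applies.
\end{proof}

We call $\LL=\dv A\nabla$ a \emph{smooth DKP operator} if $A$ is symmetric and smooth
in $\Omega$, $\delta^2|\nabla^2A|$ is bounded, and $\delta(X)\sup_{B_X}|\nabla A|$ is
a Carleson function. The heart of Theorem \ref{main} is the following special case,
which is proved in Section \ref{secUR}.

\begin{theorem}\label{UR}
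If a smooth DKP operator satisfies {\rm(W)}, then $E$ is UR.
\end{theorem}

\begin{lemma}\label{john}
If $E$ is UR and a smooth DKP operator satisfies {\rm(W)}, then $\Omega$ satisfies
the weak local John condition.
\end{lemma}

\begin{proof}
Use Lemma \ref{corona} with $\eta_0$ small and $K_0$ large. Assign to each $I$ a cube
$Q_I$ with $\ell(Q_I)\approx\ell(I)\approx\dist(I,Q_I)$. Call $I$ \emph{good} if the
cubes $Q_J$, for all Whitney cubes $J$ which meet $I$, belong to a single tree. Call
it \emph{bad} otherwise.

The indicator of the bad cubes is admissible as $\beta_I$ in Lemma \ref{potential}.
Indeed, after discarding families which pack, a bad $I$ gives two cubes $Q,Q'$ of
size $\approx\ell(I)$ near $I$, of the same generation, in different trees. Suppose
that the tree of $Q$ has the smaller top, $R$. Then $Q'\not\subset R$, since otherwise
$R$ would belong to both trees. So $Q$ is within $C\ell(Q)$ of $E\setminus R$. By the
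thin boundary property, such cubes $Q$ contribute at most $C\sigma(R)$ for each top
$R\subset Q_0$. Those contained in $Q_0$ with $R\supsetneq Q_0$ are near
$E\setminus Q_0$, and contribute at most $C\sigma(Q_0)$ altogether.

Run the diffusion generated by $\LL$ from $X$ until it reaches $E$. Its endpoint
$\xi$ has law $\omega^X$. Since $V_I\gtrsim1$ on $I$, the probability of hitting $I$
is at most $CV_I(X)$. By Lemma \ref{potential}, the expected number of bad cubes hit
is bounded. By (H) and the strong Markov property, the probability of hitting $I$ and
later leaving $B(X_I,N\ell(I))$ is at most $CN^{-\gamma}V_I(X)$. We sum this over the
bad cubes. For a large fixed $N$, with probability at least $1/2$ the path
\begin{itemize}
\item stays in $B(X,N\delta(X))$ and hits at most $N$ bad cubes, and
\item stays in $B(X_I,N\ell(I))$ after it first hits any bad cube $I$.
\end{itemize}

Fix such a path. When it hits a bad cube, join the entry point by a segment to the
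point of last exit from that cube, and continue from there. We obtain at most $N$
segments and $N+1$ arcs, whose interiors meet only good cubes. Each arc belongs to one
tree $S$. On the arc $\dist(\cdot,\Gamma_S)\approx\delta$, so it stays on one side of
$\Gamma_S$. If its endpoints are $Y$ and $Z$, replace it by the polygon which moves
vertically away from $\Gamma_S$ by $2|Y-Z|$, then parallel to $Z-Y$, and then back to
$Z$. Apply Lemma \ref{corona} to the ancestors of the cubes associated with $Y$ and
$Z$ (if $Z=\xi$, pass to the limit along the arc). It shows that at each point $P$ of
the polygon
\[
\delta(P)\gtrsim\min\big\{\delta(Y)+\operatorname{length}(Y,P),\
\delta(Z)+\operatorname{length}(P,Z)\big\}.
\]
From each junction point $Y$, the remaining length of the new path is at most
$CN^2\delta(Y)$. Hence the new path is a carrot path from $X$ to $\xi$. The endpoints
so reached have $\omega^X$-measure at least $1/2$. By \eqref{strong}, their
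$\sigma$-measure is at least $c\delta(X)^n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{cor}]
As in \cite{R}, let $\tilde A(X)$ be a smooth average of $A$ over a ball of radius
$\approx\delta(X)/100$, defined with a regularized distance. The quantities
$|A-\tilde A|$, $\delta|\nabla\tilde A|$ and $\delta^2|\nabla^2\tilde A|$ are bounded
by $C\osc_{B_X}A$. By Theorem \ref{perturb}, $\LL$ is regular if and only if
$\dv\tilde A\nabla$, respectively $\tilde A\cdot\nabla^2$, is regular. Both operators
can be written as $\dv\tilde A^{\rm sym}\nabla+\mathbf b'\cdot\nabla$ with
$|\mathbf b'|\lesssim|\nabla\tilde A|$. A second application of Theorem \ref{perturb}
removes $\mathbf b'$. So we may assume that $\LL$ is a smooth DKP operator.

The necessity now follows from Theorem \ref{UR} and Lemma \ref{john}.

For the sufficiency, which is known in this case (see \cite{H}), take $\Omega_X$ from
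Theorem \ref{ahmmt}. The DKP condition holds in $\Omega_X$ uniformly. To see this on a
ball $B(Y,r)$ with $Y\in\partial\Omega_X$, use $|\nabla A|\lesssim1/\delta(Y)$ if
$r\le\delta(Y)/4$, and the Carleson condition in $\Omega$ otherwise. In chord-arc
domains, DKP operators have $A_\infty$ elliptic measure (\cite{KP} and \cite{DJ}; see
\cite{HMMTZ}). The maximum principle gives \eqref{ample}, and Lemma \ref{BL} gives
(W).

The corollary follows from the remarks after Definition \ref{regular}.
\end{proof}

\section{Proof of Theorem \ref{UR}}\label{secUR}

Fix $\epsilon$ and write $\mathcal B=\mathcal B_\epsilon$. By Lemmas \ref{JN} and
\ref{whsa}, it is enough to find, in each cube $Q_*$, a set of measure
$c\sigma(Q_*)$ whose points lie in boundedly many cubes of $\mathcal B$ contained in
$Q_*$.

Put $\ell_*=\ell(Q_*)$. By \eqref{far} there is a corkscrew point $X_*$, with
$\delta(X_*)\approx\ell_*$, such that $\omega=\omega^{X_*}$ gives $Q_*$ mass at least
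$1/2$. Let $F_*$ be the set of $\xi\in Q_*$ for which
\[
K^{-1}r^n\le\ell_*^n\,\omega(\Delta(\xi,r))\le Kr^n\qquad(0<r\le\ell_*).
\]
By Besicovitch's covering theorem, the lower bound fails on a set of $\omega$-measure
$O(1/K)$, and the upper bound fails on a set of $\sigma$-measure $O(\ell_*^n/K)$. By
\eqref{strong} we can fix $K$ so that $\omega(F_*)\ge1/4$, and then
$\sigma(F_*)\gtrsim\ell_*^n$. From now on constants may depend on $K$.

Let $u=\ell_*^nG(X_*,\cdot)$, extended by zero, where $G$ is the Green function. We
use the standard estimate (see \cite{AGMT,HLMN})
\[
\omega(\Delta(\xi,r/C))\lesssim r^{n-1}\sup_{B(\xi,r)}G(X_*,\cdot)
\lesssim\omega(\Delta(\xi,Cr)),\qquad r\le c\,\delta(X_*).
\]
It gives
\begin{equation}\label{linear}
\sup_{B(\xi,r)}u\approx r\qquad(\xi\in F_*,\ r\le c\ell_*).
\end{equation}

Let $\alpha_Q$ be the supremum of $\delta|\nabla A|$ over the points of
$\Omega\cap B(x_Q,C_0\ell(Q))$ with $\delta\ge\ell(Q)/C_0$, where $C_0$ is a large
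constant. Then $\sum_{Q\subset Q_0}\alpha_Q^2\sigma(Q)\lesssim\sigma(Q_0)$ for all
$Q_0$. For a small $\eta$, to be chosen last, put
\[
T_j=\Big\{Q\subset Q_*:\ Q\cap F_*\ne\emptyset,\quad
j\eta\le\sum_{Q\subset Q'\subset Q_*}\alpha_{Q'}^2<(j+1)\eta\Big\}.
\]
For half of the points of $F_*$, only the indices $j\le C/\eta$ occur. By Chebyshev's
inequality it suffices to show that each $T_j\cap\mathcal B$ packs, with a uniform
constant. We may discard the cubes below some tiny size, since no estimate will depend
on it. We apply Lemma \ref{JN} again. Fix $Q_0\in T_j$, and put
\[
S=\{Q\in T_j:Q\subsetneq Q_0\},\qquad d(X)=\inf_{Q\in S}\big(|X-x_Q|+\ell(Q)\big).
\]
We may assume $S\neq\emptyset$. The function $d$ is positive and $1$-Lipschitz.

Say that a ball $B(\xi,r)$, $\xi\in E$, is \emph{$(c,M)$-good} if the points of
$\Delta(\xi,2r)$ which lie in at most $M$ cubes $Q\in S\cap\mathcal B$ with
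$\ell(Q)\le r$ have measure at least $cr^n$. We must show that
$B_0=B(x_{Q_0},r_0)$ is good with uniform constants, where $r_0=c_0\ell(Q_0)$ and
$c_0$ is small.

Let $\eps_*$ be another small parameter. A ball $B(\xi,r)$ is \emph{terminal} if
$d>\eps_*r$ at some point of $E\cap\overline B(\xi,r)$. Terminal balls are good, since
near such a point all cubes of $S$ have size $\gtrsim\eps_*r$. So we may assume that
$B_0$ is not terminal. All balls below lie in $3B_0$. Each $X\in3B_0$ is within
$Cd(X)$ of a cube of $S$ of size $\approx d(X)$. Also
$\sum_{Q\in S}\alpha_Q^2\mathbf 1_Q\le\eta$. Hence in $3B_0$
\begin{equation}\label{ud}
u\le Cd,\qquad\quad \delta|\nabla A|\le\sqrt\eta\quad\text{on }
\Omega\cap\{\delta\ge d/2\}.
\end{equation}
If $B(\xi,r)$ is not terminal, we have in addition
\begin{equation}\label{clean}
d\le\delta+\eps_*r\ \text{ in }\overline B(\xi,r/2),\qquad
\int_{\Omega\cap B(\xi,r)\cap\{\delta\ge d/2\}}\delta|\nabla A|^2\le C\eta r^n .
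\end{equation}

Let $\lambda>0$ and $|\nu|=1$. We say that $B(\xi,r)$ has \emph{lower slope
$(\lambda,\nu)$ with precision $\eps'$} if
\[
u(X)\ge\lambda\big((X-\xi)\cdot\nu-\eps'r\big)\quad\text{in }B(\xi,r).
\]
We say that it is \emph{$\eps$-flat with slope $(\lambda,\nu)$} if the set
$\{X\in B(\xi,r):(X-\xi)\cdot\nu>\eps r\}$ is contained in $\Omega$, and on that set
$|u(X)-\lambda(X-\xi)\cdot\nu|\le\eps\lambda r$. In both cases the \emph{flux} of the
ball is
\[
N=\lambda\,A(\xi+r\nu/4)\,\nu\cdot\nu .
\]
By \eqref{ud} and \eqref{clean}, the flux of a nonterminal ball of either kind is less
than a constant $N_1$.

\begin{lemma}\label{flatten}
Given $\eps,\tau,\lambda_0>0$, there is $\eps'>0$ with the following property,
provided that $\eps_*,\eta\le\eps'$. Let $B(\xi,r)$ be nonterminal, with lower slope
$\lambda\ge\lambda_0$, precision $\eps'$ and flux $N$. Then for some
$r'\in[\eps'r,r/2]$, the ball $B(\xi,r')$ is $\eps$-flat with flux at least
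$(1-\tau/2)N$.
\end{lemma}

\begin{proof}
Suppose that this fails along a sequence $\eps'\to0$. Normalize $\xi=0$, $r=1$ and
$\nu=e:=e_{n+1}$, and write $X=(x,t)$. By \eqref{ud} and \eqref{clean}, along a
subsequence the matrices converge to a constant matrix, locally uniformly in
$B_{1/2}\cap\{t>0\}$. The functions converge there to a solution $u$ with
$\lambda t\le u\le C|X|$.

Let $\lambda'\in[\lambda,C]$ be the supremum of the numbers $\mu$ such that
$u\ge\mu t$ in some half-ball about $0$. Every locally uniform limit $U$ of
$u(\rho X)/\rho$, $\rho\to0$, satisfies $U\ge\lambda't$. If the inequality were strict
somewhere, we could apply Hopf's barrier to $u-\mu t$, with $\mu<\lambda'$ close to
$\lambda'$. This would give $u\ge(\lambda'+c)t$ in a small half-ball, which is
impossible. Hence $u(\rho X)/\rho\to\lambda't$. For a fixed small $\rho$, the ball
$B_\rho$ is therefore $\eps$-flat with slope $(\lambda',e)$ for all late terms of the
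sequence. This is a contradiction.
\end{proof}

\begin{lemma}\label{key}
Given $N_0>0$, there are $\tau,\eps>0$ with the following property, provided that
$\eps_*$ and then $\eta$ are small enough. Let $B(\xi,r)$ be nonterminal and
$\eps$-flat, with flux $N\ge N_0$. Then $E\cap B(\xi,r/2)$ lies on or below a
$1$-Lipschitz graph $\Gamma$, and there are balls $B_i=B(\xi_i,r_i)$, $\xi_i\in E$,
such that:
\begin{enumerate}
\item the balls $2B_i$ are disjoint and contained in $B(\xi,r/3)$;
\item $\sum r_i^n\ge cr^n$ and $\dist(\xi_i,\Gamma)\le Cr_i$;
\item each $B_i$ is terminal, or is $\eps$-flat with flux at least $(1+\tau)N$.
\end{enumerate}
\end{lemma}

We postpone the proof to the next subsection, and first complete the proof of Theorem
\ref{UR}.

\emph{A first flat ball.} By \eqref{linear} there is $Y\in\frac18B_0$ with
$u(Y)\gtrsim r_0$. By \eqref{ud} and \eqref{clean}, $\delta(Y)\gtrsim r_0$. Let
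$\xi\in E$ be nearest to $Y$, and put $\nu=(Y-\xi)/\delta(Y)$. If $\eta\le\eps_*^2$,
then $|\nabla A|\le1/r_0$ in $B(Y,\delta(Y)-\eps_*r_0)$. Hopf's barrier gives
\[
u(Z)\ge\lambda_0\big(\delta(Y)-\eps_*r_0-|Z-Y|\big),
\]
where $\lambda_0$ does not depend on the small parameters. If $\eps_*\le c\,\eps'^2$,
the ball $B(\xi,c\eps'r_0)$ has lower slope $(\lambda_0,\nu)$ with precision $\eps'$.
By Lemma \ref{flatten}, $B_0$ contains a ball of comparable radius which is terminal,
or is $\eps$-flat with flux at least $N_0:=c\lambda_0$. It suffices to show that this
ball is good.

\emph{Induction on the flux.} We claim that, for each $k\ge0$, the terminal balls and
the $\eps$-flat balls with flux at least $\max\{N_0,N_1(1+\tau)^{-k}\}$ are
$(c_k,M_k)$-good. For $k=0$ all these balls are terminal.

Assume the claim for $k$, and apply Lemma \ref{key} to a nonterminal ball of level
$k+1$. Each $B_i$ is $(c_k,M_k)$-good, with a corresponding set $G_i\subset2B_i$. The
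union $G$ of these sets has measure at least $c\,c_kr^n$. A point of $G_i$ lies in at
most $M_k+C$ cubes of $S\cap\mathcal B$ of size at most $C'r_i$. If $C'$ is large, the
bigger cubes which contain it satisfy $\dist(Q,\Gamma)\le\ell(Q)$. By Lemma
\ref{graph} and Chebyshev's inequality, half of the points of $G$ lie in boundedly
many of those. This proves the claim for $k+1$.

After $\log(N_1/N_0)/\log(1+\tau)$ steps, all fluxes above $N_0$ are covered. Thus
$B_0$ is good, and Theorem \ref{UR} follows. \qed

\subsection{Proof of Lemma \ref{key}}

Normalize $\xi=0$, $r=10$, $\nu=e$ and $N=1$, so that $\lambda\approx1$. The
parameters are chosen in the order
\[
p,\ \theta_1,\ \theta,\ \tau,\ \eps,\ \eps',\ M,\ c_*,\ \eps_*,\ \eta .
\]
Here $p$ and $M$ are large and the others are small, and $\eps'$ comes from Lemma
\ref{flatten}. Constants may depend on $p$ and, once it is fixed, on $\theta$.

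\smallskip\noindent\emph{Step 1. An envelope of cones.}
Every $Y\in B_9\cap\{t=0\}$ has $\delta(Y)\lesssim\eps$. Indeed, if
$B(Y,\rho)\subset\Omega$ and $100\eps\le\rho\le1$, Harnack's inequality gives
$\rho\lesssim u(Y+\rho e/2)\lesssim u(Y+20\eps e)\lesssim\eps$. Define
\[
\mathcal O=\{Z\in\overline B_5:\delta(Z)\le d(Z)/2\},\qquad
\varphi(x)=\max_{Z\in\mathcal O}\big(Z_{n+1}-\theta|x-Z'|\big),
\]
where $Z'$ is the projection of $Z$ on $\R^n$. Let $\Gamma$ be the graph of $\varphi$.
The set $\mathcal O$ contains $E\cap B_5$, and $d\lesssim\eps_*$ on $\mathcal O$ by
\eqref{clean}. So $|\varphi(x)|\lesssim\eps$ for $|x|\le4$. For such $x$ choose a
maximizer $z(x)\in\mathcal O$, which lies on $\Gamma$, and put
\[
y(x)=(x,\varphi(x)),\qquad l(x)=|z(x)'-x|,\qquad R(x)=l(x)+d(z(x))\lesssim\eps .
\]

Let $D=\{|x|<3,\ \varphi(x)<t<3\}$ and $\varrho=t-\varphi(x)$. Then $D\subset\Omega$,
and in $D$ we have $\delta>d/2$ and $\delta\gtrsim\varrho$. Consequently
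\begin{equation}\label{smallA}
\varrho|\nabla A|\lesssim\sqrt\eta,\qquad\varrho^2|\nabla^2A|\lesssim1,\qquad
\int_D\varrho|\nabla A|^2\lesssim\eta .
\end{equation}
By \eqref{ud}, $u\le C_1\eps$ on $\Gamma\cap\partial D$. Let $v$ solve $\LL v=0$ in
$D$ with boundary values $(u-C_1\eps)_+$, and extend it by zero below $\Gamma$. Then
\[
0\le v\le u\le Cd,\qquad |v-\lambda t|\lesssim\eps\quad\text{in }D .
\]
If $\theta,\eps,\eta$ are small in terms of $\theta_1$, then at the points of $D$ with
$|x|\le2$ and $t\le2$,
\begin{equation}\label{monotone}
v_t\approx v/\varrho,\qquad|\nabla_xv|\le\theta_1v_t,\qquad
\varrho|\nabla^2v|\lesssim v_t .
\end{equation}
The first two relations follow by compactness. Where $\varrho$ stays bounded below,
$v\to\lambda t$ in $C^1$. Where $\varrho\to0$, rescale by $\varrho$ and normalize $v$.
By \eqref{smallA} and Carleson's estimate, the limit is a positive solution of a
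constant coefficient equation in a half-space, vanishing on its boundary. Such a
solution is a multiple of $t$. The third relation is the Schauder estimate.

\smallskip\noindent\emph{Step 2. A differential inequality.}
By \eqref{monotone} we can take $(x,s)$, with $s=v(x,t)$, as coordinates, and write
$t=\psi(x,s)$. In these coordinates $\nabla$ and $\dv$ act on $x$, with $s$ fixed. The
symbol $|\nabla A|$ keeps its original meaning. Write
\begin{gather*}
A=\begin{pmatrix}A'&b\\ b^T&a_0\end{pmatrix},\qquad q=\nabla\psi,\qquad
\mathbf n=(-q,1),\\
a=A\mathbf n\cdot\mathbf n,\qquad k=a/\psi_s,\qquad J=A'q-b .
\end{gather*}
The full gradient of $v$ is $\mathbf n/\psi_s$, and $dX=\psi_s\,dx\,ds$. So $\LL v=0$
becomes
\begin{equation}\label{system}
k_s=\dv J,\qquad q_s=\nabla(a/k).
\end{equation}
We have $|q|\le\theta_1$ and $k\approx v_t\approx s/\varrho$. Let $H=\nabla q$, a
symmetric matrix, and let $\mathcal D=|H|+|\nabla k|/k$. By \eqref{system}, the
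quantities $\mathcal D+|\nabla A|$ and $|\nabla_X^2v|/v_t+|\nabla A|$ are comparable.
Hence both are $O(1/\varrho)$.

Put $F=k^p(1-p|q|^2)$. We claim that, for suitable $p$ and $\theta_1$ depending only on
$n$ and the ellipticity, there is a vector field $\mathcal Y$ such that
\begin{gather}
\partial_s(sF_s-F)-\dv(s\mathcal Y)\ge
s\,k^{p-2}\big(c\,\mathcal D^2-C|\nabla A|^2\big),\label{ineq}\\
|sF_s|+k|s\mathcal Y|\lesssim k^p\varrho\,(\mathcal D+|\nabla A|)\lesssim k^p .
\label{size}
\end{gather}

By \eqref{system}, $F_s=F_k\dv J+F_q\cdot\nabla\psi_s$. Differentiating again,
$F_{ss}=\mathcal Q+\dv(F_kJ_s+F_q\psi_{ss})$, where
\[
\mathcal Q=F''\big[(k_s,q_s),(k_s,q_s)\big]-\nabla F_k\cdot J_s-\psi_{ss}\dv F_q
\]
and $F''$ is the Hessian of $F$ in $(k,q)$. For a constant $C_2$, define
\[
W=k^{p-2}\Big(C_2\,p\,A'q-\frac{2p(p-1)}{p-2}\,b\Big),\qquad
\mathcal Z=A'HW-\tr(A'H)\,W,
\]
and $\mathcal Y=F_kJ_s+F_q\psi_{ss}-\mathcal Z$. Then \eqref{size} holds, and the left
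side of \eqref{ineq} equals $s(\mathcal Q+\dv\mathcal Z)$. The third derivatives of
$\psi$ cancel in $\dv\mathcal Z$. Thus $\mathcal Q+\dv\mathcal Z$ is a quadratic form
in the first derivatives of $k$, $q$ and $A$.

The terms which contain a derivative of $A$ are
$O\big(k^{p-2}|\nabla A|(\mathcal D+|\nabla A|)\big)$. By homogeneity in $k$ and
continuity in $q$, it is therefore enough to prove that the form is positive definite
when $k=1$, $q=0$ and $A$ is constant. In that case
\[
k_s=\tr(A'H),\qquad q_s=-2Hb-a_0\nabla k,\qquad J_s=A'q_s .
\]
We compute
\begin{align*}
\mathcal Q&=p(p-1)\big(k_s^2+a_0A'\nabla k\cdot\nabla k+2A'\nabla k\cdot Hb\big)
+O(p\mathcal D^2),\\
\dv\mathcal Z&=C_2\,p\big(\tr(A'HA'H)-k_s^2\big)
-2p(p-1)\big(A'\nabla k\cdot Hb-k_s\,b\cdot\nabla k\big).
\end{align*}
The term $O(p\mathcal D^2)$ comes from $-pk^p|q|^2$, and its constant does not depend
on $p$ or $C_2$. The sum is
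\begin{multline*}
p(p-1)\big[(k_s+b\cdot\nabla k)^2+(a_0A'-b\otimes b)\nabla k\cdot\nabla k\big]\\
+C_2\,p\big(\tr(A'HA'H)-k_s^2\big)+O(p\mathcal D^2).
\end{multline*}
By ellipticity the bracket is at least $c(k_s^2+|\nabla k|^2)$, and
$\tr(A'HA'H)\ge c|H|^2$. We choose first $C_2$ and then $p$ large. This proves
\eqref{ineq}.

\smallskip\noindent\emph{Step 3. A stopping height.}
Put
\[
h(x)=\sup_{|x'|\le4}\big(R(x')-|x-x'|/4\big).
\]
This function is $\frac14$-Lipschitz, and $0<R\le h\lesssim\eps$. Let
\[
\mathcal N_0=\{|x|\le2:\ d(z(x))\ge\eps_*h(x)\},\qquad
\mathcal N=\bigcup_{x\in\mathcal N_0}B(x,h(x))\subset\R^n .
\]
If $x\in\mathcal N_0$, a point $\xi'\in E$ nearest to $z(x)$ has
$d(\xi')\ge d(z(x))/2$. So $B(\xi',h(x)/4)$ is terminal, and $\xi'$ is within $Ch(x)$
of $y(x)$. If $|\mathcal N|\ge c_*$, Vitali's covering lemma gives the required balls.
We assume from now on that $|\mathcal N|<c_*$.

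\smallskip\noindent\emph{Step 4. Sliding along a cone.}
Fix $|x|\le2$, and write $y,z,h$ for $y(x),z(x),h(x)$. Put $w=z-y$. We claim that
\begin{equation}\label{slide}
u(Y+w)\ge(1-\tau/2)\,v(Y)-o_\eta(1)\,h\qquad\text{for }Y\in B(y,2h),
\end{equation}
where $o_\eta(1)\to0$ as $\eta\to0$.

This is trivial if $Y$ is below $\Gamma$. Since $w_{n+1}=\theta|w'|$, translation by
$w$ maps $\{t>\varphi\}$ into itself. Let $O=D\cap B(y,Th)$, where $T=T(\tau)$ is large
and $\eps\ll1/T$. Let $\bar v$ solve $\LL\bar v=0$ in $O$ with boundary values
$v(\cdot+w)$. Rescale by $h$. By \eqref{smallA}, as $\eta\to0$ the matrices $A$ and
$A(\cdot+w)$ approach the same constant matrix on compact subsets. The functions
$\bar v$ and $v(\cdot+w)$ are uniformly bounded and uniformly H\"older continuous up to
$\partial O$. By compactness, $|\bar v-v(\cdot+w)|\le o_\eta(1)h$.

On $\Gamma$ we have $v-\bar v\le0$. On the spherical part of $\partial O$, H\"older
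continuity and Carleson's estimate give $|v-\bar v|\lesssim T^{-\gamma}v(y+The)$. By the
maximum principle and the boundary Harnack principle,
$v-\bar v\le CT^{-\gamma}v$ in $D\cap B(y,2h)$. Since $v\le u$, \eqref{slide} follows.

We deduce that, for $|x|\le2$ and $e^{-2M}h(x)\le s\le\lambda$,
\begin{equation}\label{kbound}
k\le C_M,\qquad\text{and}\qquad k\le C\ \text{ if }x\notin\mathcal N .
\end{equation}
Here $C$ does not depend on $\tau$, $\eps$ or $M$. Indeed, if $\varrho\ge h$, then
$v\lesssim d\lesssim\varrho$. If $\varrho<h$, boundary H\"older continuity gives
$s\lesssim h(\varrho/h)^\gamma$. Hence $\varrho\ge c_Mh$ and $k\le C_M$. If also
$x\notin\mathcal N$, then \eqref{slide} gives
\[
v(y+\varrho e)\lesssim d(z+\varrho e)+o_\eta(1)h
\lesssim\varrho+\eps_*h+o_\eta(1)h\lesssim\varrho .
\]

\smallskip\noindent\emph{Step 5. Integration.}
Let $\chi(x)\ge0$ be smooth and supported in $\{|x|\le1\}$, with $\int\chi=1$ and
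$\chi\gtrsim1$ for $|x|\le1/2$. Let $\varpi(s)\ge0$ be smooth, equal to $1$ for
$s\le\lambda/2$ and to $0$ for $s\ge\lambda$. Let
\[
g(x,s)=\min\Big\{1,\ \Big(\frac1M\log\frac{e^{2M}s}{h(x)}\Big)_+\Big\},\qquad
dm=\chi g_s\,dx\,ds .
\]
Then $m$ is a probability measure on the layer $e^{-2M}h\le s\le e^{-M}h$, where
$g_s=1/(Ms)$. Its projection on $\R^n$ is $\chi\,dx$. Below, $o(1)$ denotes a quantity
which can be made as small as we wish by choosing $\eps,M,c_*,\eps_*,\eta$ in this
order.

Multiply \eqref{ineq} by $\zeta=\chi g\varpi$ and integrate. With
$\mathcal E=\iint\zeta sk^{p-2}\mathcal D^2\,dx\,ds$, we obtain
\[
c\,\mathcal E\le\iint(F-sF_s)\zeta_s+\iint s\mathcal Y\cdot\nabla\zeta
+C\iint\zeta sk^{p-2}|\nabla A|^2 .
\]
The last term is at most $C_M\eta$, by \eqref{smallA} and \eqref{kbound}. For each fixed
$s_0>0$ we have $k\to1$, $q\to0$ and $\mathcal D\to0$ uniformly in $\{s\ge s_0\}$ as
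$\eps,\eta\to0$. So the term containing $\varpi'$ equals $-1+o(1)$. By \eqref{size} and
\eqref{kbound}, the part $s\le s_0$ of the term containing $\nabla\chi$ is
$O(s_0)+C_Mc_*$. Hence that term is $o(1)$. Since $|\nabla g|\le1/h$, and $\nabla g$ is
supported in the layer, the term containing $\nabla g$ is $O(e^{-M})+C_Mc_*$. Thus
\begin{equation}\label{energy}
c\,\mathcal E\le\int F\,dm-1+C\int k^p\varrho\,(\mathcal D+|\nabla A|)\,dm+o(1).
\end{equation}
By \eqref{size} and \eqref{kbound}, this first gives $\mathcal E\lesssim1$. The part of
the layer where $g<M^{-1/2}$ has $m$-measure $M^{-1/2}$. On the rest of the layer,
$\int k^p\varrho^2\mathcal D^2dm\lesssim M^{-1/2}\mathcal E$. So the last integral in
\eqref{energy} is $o(1)$, and $\int F\,dm\ge1-o(1)$.

Define the pointwise flux
\[
\mathsf N=\frac{A\nabla_Xv\cdot\nabla_Xv}{|\nabla_Xv|}=\frac{k}{\sqrt{1+|q|^2}} .
\]
Since $\mathsf N^p\ge k^p(1-\frac p2|q|^2)$, we conclude that
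\begin{equation}\label{gain}
\int\mathsf N^p\,dm\ge1+\frac p2\int k^p|q|^2\,dm-o(1).
\end{equation}

\smallskip\noindent\emph{Step 6. The cones force a gain.}
We first show that
\begin{equation}\label{tilt}
\int|q|\,dm+m\{k<1/2\}\ge c,
\end{equation}
where $c$ does not depend on $\tau$ or on the later parameters.

Call $x$ \emph{dominant} if $h(x)\le2R(x)$. If $x$ is not dominant, there is $x'$ with
$R(x')>2R(x)+|x-x'|/4$. Iterating, we find that each point of $\{|x|\le1/4\}$ is within
$8R(x')$ of a dominant point $x'$. Vitali's lemma gives dominant points $x_i$, with
$R_i=R(x_i)$, such that the balls $B(x_i,2R_i)\subset\{|x|\le1/2\}$ are disjoint and
$\sum R_i^n\gtrsim1$. The points $x_i\in\mathcal N_0$ contribute $O(c_*)$ to this sum,
and we discard them. For the others, $l_i=l(x_i)\ge R_i/2$.

Let $\mathbf e_i=(z(x_i)'-x_i)/l_i$. Then
$\varphi(x_i+l_i\mathbf e_i)-\varphi(x_i)=\theta l_i$. Since $\varphi$ is
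$\theta$-Lipschitz,
\[
\varphi(x+l_i\mathbf e_i)-\varphi(x)\ge\theta l_i/2\qquad\text{for }|x-x_i|\le l_i/4 .
\]
Let $3e^{-2M}R_i\le s\le e^{-M}R_i/2$. If $k(x,s)\ge1/2$, then
$\psi(x,s)\le\varphi(x)+Cs$. Since $\psi\ge\varphi$ everywhere, it follows that
\[
\int_0^{l_i}|q(x+\rho\mathbf e_i,s)|\,d\rho\ge\theta l_i/2-Cs\ge\theta l_i/4 .
\]
Integration in $x$ gives
$\int_{B(x_i,2R_i)}\big(|q|+\mathbf 1_{\{k<1/2\}}\big)\,dx\gtrsim R_i^n$. On this ball
$R_i/2\le h\le3R_i$, so $g_s=1/(Ms)$ for the stated values of $s$. Integrating in $s$ and
summing in $i$ proves \eqref{tilt}.

Now suppose that $m\{\mathsf N\ge1+3\tau\}\le\tau$. By \eqref{kbound},
$\int(\mathsf N^p-1)_+dm\le C\tau+o(1)$. Then \eqref{gain} gives
\[
\int|\mathsf N^p-1|\,dm+\int k^p|q|^2dm\le C\tau+o(1).
\]
Since $\mathsf N\le k$, this contradicts \eqref{tilt} if $\tau$ is a small enough
constant. We fix such a $\tau$, and conclude that
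\[
m\{\mathsf N\ge1+3\tau\}>\tau .
\]

\smallskip\noindent\emph{Step 7. The new balls.}
Let $\Sigma$ be the part of the layer where
\[
\mathsf N\ge1+3\tau,\qquad x\notin\mathcal N,\qquad\chi\ge c\tau,\qquad g\ge M^{-1/2}.
\]
Then $m(\Sigma)\ge3\tau/4$. Let $X\in\Sigma$ and $\varrho=\varrho(X)$. On
$B(X,\varrho/4)$ we have $k\approx1$, $s\approx\varrho$ and
$\zeta\gtrsim\tau M^{-1/2}$. Fubini's theorem gives
\[
\int_\Sigma\Big(\varrho^{1-n}\int_{B(X,\varrho/4)}|\nabla_X^2v|^2\Big)\,dm
\lesssim\tau^{-1}M^{-1/2}(\mathcal E+\eta).
\]
So the expression in parentheses is at most $M^{-1/4}$ on a set
$\Sigma'\subset\Sigma$ with $m(\Sigma')\ge\tau/2$. The projection of $\Sigma'$ on $\R^n$
has measure $\gtrsim\tau$.

Let $X=y+\varrho e\in\Sigma'$, where $y=y(x)$, and consider the function
$v(y+\varrho Y)/\varrho$. As $M\to\infty$ and $\eta\to0$, every limit of such functions
is a positive solution of a constant coefficient equation above a Lipschitz graph
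through $0$, and it vanishes on and below that graph. The limit is affine on a ball.
By analyticity it is the positive part of a linear function. Hence, uniformly in
$X\in\Sigma'$,
\[
v(y+Y)\ge\nabla_Xv(X)\cdot Y-o(1)\varrho\qquad\text{for }|Y|\le2\varrho .
\]

Let $\xi'\in E$ be nearest to $z(x)$. Then $|\xi'-z(x)|\le\eps_*h(x)$, while
$c_Mh(x)\le\varrho\ll h(x)$. By \eqref{slide}, the ball $B(\xi',\varrho)$ has lower
slope
\[
\lambda'=(1-\tau/2)|\nabla_Xv(X)|,\qquad\nu'=\nabla_Xv(X)/|\nabla_Xv(X)|,
\]
with precision $\eps'$, provided that $M$ is large and then $\eps_*$ and $\eta$ are
small. By \eqref{smallA}, its flux is $(1-\tau/2)\mathsf N(X)+o_\eta(1)$. Either this
ball is terminal, or Lemma \ref{flatten} gives a concentric $\eps$-flat ball, of radius
at least $\eps'\varrho$, with flux at least
\[
(1-\tau/2)^2(1+3\tau)-o_\eta(1)\ge1+\tau .
\]

Thus, for each $x$ in a set of measure $\gtrsim\tau$, we have found a ball as in (3). Its
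center is within $Ch(x)$ of $y(x)$, and its radius lies between $\eps'c_Mh(x)$ and
$h(x)$. Vitali's lemma, applied to the balls $B(x,C'h(x))$ with $C'$ large, gives (1)
and (2). \qed

\begin{thebibliography}{AHMMT}

\bibitem[AGMT]{AGMT} J. Azzam, J. Garnett, M. Mourgoglou and X. Tolsa, \emph{Uniform
rectifiability, elliptic measure, square functions, and $\varepsilon$-approximability
via an ACF monotonicity formula}, Int. Math. Res. Not. (2023).

\bibitem[AHMMT]{AHMMT} J. Azzam, S. Hofmann, J. M. Martell, M. Mourgoglou and X. Tolsa,
\emph{Harmonic measure and quantitative connectivity: geometric characterization of the
$L^p$-solvability of the Dirichlet problem}, Invent. Math. \textbf{222} (2020),
881--993.

\bibitem[BL]{BL} B. Bennewitz and J. Lewis, \emph{On weak reverse H\"older inequalities
for nondoubling harmonic measures}, Complex Var. Theory Appl. \textbf{49} (2004),
571--582.

\bibitem[CFMS]{CFMS} L. Caffarelli, E. Fabes, S. Mortola and S. Salsa, \emph{Boundary
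behavior of nonnegative solutions of elliptic operators in divergence form}, Indiana
Univ. Math. J. \textbf{30} (1981), 621--640.

\bibitem[CHM]{CHM} M. Cao, P. Hidalgo-Palencia and J. M. Martell, \emph{Carleson measure
estimates, corona decompositions, and perturbation of elliptic operators without
connectivity}, Math. Ann. (2024).

\bibitem[CHMT]{CHMT} J. Cavero, S. Hofmann, J. M. Martell and T. Toro,
\emph{Perturbations of elliptic operators in 1-sided chord-arc domains. Part II},
arXiv:1908.02268.

\bibitem[CFL]{CFL} F. Chiarenza, M. Frasca and P. Longo, \emph{$W^{2,p}$-solvability of
the Dirichlet problem for nondivergence elliptic equations with VMO coefficients},
Trans. Amer. Math. Soc. \textbf{336} (1993), 841--853.

\bibitem[DJ]{DJ} G. David and D. Jerison, \emph{Lipschitz approximation to
hypersurfaces, harmonic measure, and singular integrals}, Indiana Univ. Math. J.
\textbf{39} (1990), 831--845.

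\bibitem[DS]{DS} G. David and S. Semmes, \emph{Analysis of and on uniformly rectifiable
sets}, Amer. Math. Soc., 1993.

\bibitem[DW]{DW} M. Dindo\v s and T. Wall, \emph{The $L^p$ Dirichlet problem for
second-order, non-divergence form operators: solvability and perturbation results},
J. Funct. Anal. \textbf{261} (2011), 1753--1774.

\bibitem[FKP]{FKP} R. Fefferman, C. Kenig and J. Pipher, \emph{The theory of weights and
the Dirichlet problem for elliptic equations}, Ann. of Math. \textbf{134} (1991),
65--124.

\bibitem[GT]{GT} D. Gilbarg and N. Trudinger, \emph{Elliptic partial differential
equations of second order}, second edition, Springer, 1983.

\bibitem[H]{H} S. Hofmann, \emph{The Dirichlet problem for elliptic equations with
singular drift terms}, arXiv:2502.03665.

\bibitem[HLe]{HLe} S. Hofmann and P. Le, \emph{BMO solvability and absolute continuity
of harmonic measure}, J. Geom. Anal. \textbf{28} (2018), 3278--3299.

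\bibitem[HLMN]{HLMN} S. Hofmann, P. Le, J. M. Martell and K. Nystr\"om, \emph{The
weak-$A_\infty$ property of harmonic and $p$-harmonic measures implies uniform
rectifiability}, Anal. PDE \textbf{10} (2017), 513--558.

\bibitem[HL]{HL} S. Hofmann and J. Lewis, \emph{The Dirichlet problem for parabolic
operators with singular drift terms}, Mem. Amer. Math. Soc. \textbf{151} (2001),
no. 719.

\bibitem[HMM]{HMM} S. Hofmann, J. M. Martell and S. Mayboroda, \emph{Uniform
rectifiability, Carleson measure estimates, and approximation of harmonic functions},
Duke Math. J. \textbf{165} (2016), 2331--2389.

\bibitem[HMMTZ]{HMMTZ} S. Hofmann, J. M. Martell, S. Mayboroda, T. Toro and Z. Zhao,
\emph{Uniform rectifiability and elliptic operators satisfying a Carleson measure
condition}, Geom. Funct. Anal. \textbf{31} (2021), 325--401.

\bibitem[KP]{KP} C. Kenig and J. Pipher, \emph{The Dirichlet problem for elliptic
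equations with drift terms}, Publ. Mat. \textbf{45} (2001), 199--217.

\bibitem[R]{R} C. Rios, \emph{The Dirichlet problem for elliptic equations in divergence
and nondivergence form with singular drift term}, arXiv:math/0510393.

\end{thebibliography}
\end{document}
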